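\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,cite}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\tot}{\mathbin{\widetilde{\otimes}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\begin{center}
{\Large\bf The $E_8$ Spectrum of the Dilute $A_3$ Model\\ and Vertex Operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The dilute $A_3$ model is the solvable lattice version of the Ising model in a magnetic field. Realizing its vertex operators as unitary intertwiners for a dynamical tensor product attached to $U_q(E_8^{(1)})$, we construct a Gibbs measure of the model on the triangular lattice for every positive value of the field. We prove that the spectrum of the transfer matrix is built from eight species of particles, that all eight occur, and that their mass ratios tend to those predicted by Zamolodchikov. No hypothesis on Bethe roots or on corner transfer matrices is used.
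\end{abstract}

\section{The Dilute $A_3$ Model}
We first fix the model, following \cite{WNS,WPSN}, and recall what has been predicted about its spectrum.

\subsection{Definition of the Model}
Let $0<p<1$ and $\lambda=5\pi/16$. We set
\begin{gather*}
\vartheta_1(x)=2\sum_{n\ge0}(-1)^np^{(n+1/2)^2}\sin(2n+1)x,\qquad
\vartheta_4(x)=\sum_{n\in\Z}(-1)^np^{n^2}e^{2inx},\\
\theta_m=\vartheta_4(m\lambda),\qquad s_a=(-1)^a\vartheta_1(4a\lambda)/\theta_{2a}\quad(a=1,2,3).
\end{gather*}

\begin{dfn}
The dilute $A_3$ model on the triangular lattice $\Z+\Z\epsilon$, $\epsilon=e^{i\pi/3}$, has a height $\sigma_x\in\{1,2,3\}$ at each site. An elementary triangle has a weight $w_{abc}$, symmetric in its heights. The weight is zero if both $1$ and $3$ occur, and otherwise it is the positive number
\begin{equation}\label{weights}
w_{aaa}=\frac{\vartheta_1(2\lambda)}{\vartheta_1(\lambda)}\frac{\theta_{2a}}{\sqrt{\theta_{2a-1}\theta_{2a+1}}},\qquad
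w_{a,a,a\pm1}=\Bigl(\frac{s_{a\pm1}}{s_a}\Bigr)^{1/6}\sqrt{\frac{\theta_{2a\mp1}}{\theta_{2a\pm1}}}.
\end{equation}
\end{dfn}
Up to normalization and gauge, these are the weights of \cite{WNS,WPSN} in regime $2^+$ at the spectral parameter $\lambda$, where a square face splits into two triangles. The nome $p$ plays the role of the magnetic field. We write $a\sim b$ if $|a-b|\le1$.

Let $\mu$ be a Gibbs measure invariant under all symmetries of the lattice. For a local function $f$ of the heights in the closed upper half plane, let $f^\flat$ be the complex conjugate of its mirror image in the real axis. We call $\mu$ reflection positive if $\mu(f^\flat f)\ge0$ for all such $f$. The form $\mu(f^\flat g)$ then defines a Hilbert space $\cH_\mu$. The translations by $1$ and by $\epsilon$ induce on it the shift $\mathsf U$ and the transfer matrix $\mathsf T$.

\subsection{The $E_8$ Conjecture}
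Define $0<q<1$ by $\log p\,\log q=\pi^2/16$, and put $\omega=2\pi i/\log q$. Let $I$ be the adjacency matrix of the $E_8$ diagram, labelled as the chain $1,\dots,7$ with $8$ joined to $5$. Define matrices $c(l)$ by
\[
c(0)=0,\qquad c(1)=1,\qquad c(l+1)+c(l-1)=Ic(l).
\]
For $0\le l\le30$ they have non-negative entries and $c(30-l)=c(l)$. The matrix $N=\frac12\sum_{l=1}^{29}c(l)=(2-I)^{-1}$ has positive integer entries, and $N_{11}=2$. With $E(z)=\prod_{n\ge0}(1-q^{60n}z)(1-q^{60n+60}/z)$ we set
\begin{equation}\label{tau}
\tau_{kj}(v)=(-z)^{N_{kj}}\prod_{l=1}^{29}\Bigl(\frac{E(q^l/z)}{E(q^lz)}\Bigr)^{c_{kj}(l)},\qquad z=q^v.
\end{equation}
From $E(q^{60}/z)=E(z)=-zE(1/z)$ one checks that, for each $j$, the functions $t_k=\tau_{kj}$ satisfy
\begin{equation}\label{Tsys}
t_k(v+\omega)=t_k(v),\quad t_k(v)t_k(v+30)=1,\quad t_k(v+1)t_k(v-1)=\prod_lt_l(v)^{I_{kl}}.
\end{equation}
They are holomorphic for $-1<\re v<31$, with zeros of order $c_{kj}(l)$ at $l+\omega\Z$. Their modulus is $1$ on the lines $\re v=0,30$, and hence less than $1$ between these lines.

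For $\bn\in\Z_{\ge0}^8$, let $\Sigma_\bn$ be the compact set of $8$-tuples
\[
t_k(v)=\prod_{j=1}^8\prod_{i=1}^{n_j}\tau_{kj}(v-\zeta_{ji}),\qquad \zeta_{ji}\in i\R/\omega\Z.
\]
Such a tuple describes $n_j$ particles of species $j$ with rapidities $\zeta_{ji}$. We write $(j)$ for the $j$-th unit vector, so that $\Sigma_{(j)}$ is a circle.

\begin{conj}\label{conj}
The model has an invariant, reflection positive Gibbs measure $\mu$, and there is a decomposition $\cH_\mu=\bigoplus_\bn\cH_\bn$ reducing $\mathsf U$ and $\mathsf T$, with the following properties.
\begin{itemize}
\item[(i)] $\cH_0=\C1$, and the joint spectrum of $(\mathsf U,\mathsf T)$ on $\cH_\bn$ is contained in $\{(t_1(30),t_1(20)):t\in\Sigma_\bn\}$.
\item[(ii)] For each $j=1,\dots,8$ the space $\cH_{(j)}$ is non-zero, and the joint spectrum on it is the whole curve $(\tau_{1j}(30-\zeta),\tau_{1j}(20-\zeta))$, $\zeta\in i\R$.
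\end{itemize}
\end{conj}

Zamolodchikov \cite{Z} predicted that the critical Ising model perturbed by a magnetic field has eight particles, whose masses form a Perron--Frobenius vector of $I$. Bazhanov, Nienhuis and Warnaar \cite{BNW} found these masses in the dilute $A_3$ model from a string hypothesis on the Bethe roots. They also observed that the resulting equations are those of an $E_8$ face model. The functions $\tau_{1j}$ were obtained on the same basis in \cite{MO,BS}; see also \cite{Su}. They were recovered from free fields in \cite{HJKOS}, under the usual assumptions of the corner transfer matrix method.

Conjecture \ref{conj} is an infinite volume formulation of these predictions. As far as we know, no lattice model has been proved to have this spectrum. For the critical nearest neighbour Ising model in a field $h$, the mass gap is known to be of order $h^{8/15}$ \cite{CJN}.

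We prove the conjecture in Theorem \ref{main}. The guiding idea is that of Konno \cite{Ko}: face type vertex operators are intertwiners for a tensor product over the functions of the dynamical variables, in which the elliptic parameter is shifted by the level.

\section{Representations of $U_q(E_8^{(1)})$}
This section collects the known facts that we need. Let $U$ be the quantum affine algebra of type $E_8^{(1)}$, with the node $0$ joined to $1$. We use generators $e_i,f_i,k_i^{\pm1}=q^{\pm h_i/2}$ such that
\[
[e_i,f_i]=\frac{k_i^2-k_i^{-2}}{q-q^{-1}},\qquad \Delta(x)=x\otimes k_i^{-1}+k_i\otimes x\quad(x=e_i,f_i).
\]
Then $\Delta$ respects the involution $e_i^*=f_i$, $k_i^*=k_i$. We normalize $(\alpha_i,\alpha_i)=2$ and $(\Lambda_0,\Lambda_0)=(\Lambda_0,\rho)=0$. Note that $(\rho,\delta)=30$. The universal $R$ matrix has the form
\[
\cR=q^{\mathsf t/2}\Bigl(\sum_{\gamma\ge0}\Theta_\gamma\Bigr)q^{\mathsf t/2},\qquad \Theta_\gamma\in U^-_{-\gamma}\otimes U^+_\gamma,\quad\Theta_0=1,
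\]
where $\mathsf t$ acts by the inner product of the two weights. We write $\check\cR$ for $\cR$ followed by the flip.

\subsection{Finite Dimensional Representations}
For a module $M$, let $M^u$ be its twist by $e_i\mapsto q^{u/30}e_i$, $f_i\mapsto q^{-u/30}f_i$. Let $\bar M$ be its twist by $e_i\mapsto-f_i$, $f_i\mapsto-e_i$, $k_i\mapsto k_i^{-1}$. If $M$ is real and unitary, its dual module is $M^*=\bar M^{-30}$.

\begin{prop}\label{facts}
The fundamental modules $V_1,\dots,V_8$ can be normalized so that the following hold.
\begin{itemize}
\item[(1)] $V_j$ is real, simple and unitary, and $\bar V_j\cong V_j$.
\item[(2)] $V_{j_1}^{u_1}\otimes\cdots\otimes V_{j_n}^{u_n}$ is simple unless some $q^{u_a-u_b}$ equals $q^m$ for an integer $m$ with $2\le|m|\le30$.
\item[(3)] There are non-zero homomorphisms
\[
V_k^{-1}\otimes V_k^{1}\to\bigotimes_{l:\,I_{kl}=1}V_l,\qquad V_1^{-10}\otimes V_1^{10}\to V_1.
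\]
\item[(4)] As $U_q(E_8)$-modules, $V_1=\mathbf{248}\oplus\mathbf1$ and $V_7=\mathbf{3875}\oplus\mathbf{248}\oplus\mathbf1$.
\item[(5)] On $V_j\otimes V_k^u$, the series $\cR$ is a constant times $f_{jk}(q^u)^{\pm1}\bar R(u)$, where
\[
f_{jk}(z)=\prod_{l\ge1}\Bigl(\frac{1-q^{l-1}z}{1-q^{l+1}z}\Bigr)^{c_{jk}(l)}.
\]
The normalized $R$ matrix $\bar R(u)$ is rational in $q^{u/30}$. It is regular and invertible wherever the tensor product is simple.
\end{itemize}
\end{prop}
For (1) see \cite{Ka,N3}. The invariant form is positive for small $q$. It is non-degenerate for all $0<q<1$ because the specialization of $V_j$ stays simple \cite{N1}, so it stays positive. We choose the signs of the spectral parameters so that all $V_j$ have the same Drinfeld root.

For (2) see \cite{FM}. The maps in (3) come from the $T$-system \cite{N2} and from Dorey's rule \cite{OS}, with the factors ordered as in the evaluation $V^*\otimes V\to\C$. The composition factors involved are the same for all $q$ other than roots of unity \cite{N1}. For (4) see \cite{Ch}, and for (5) see \cite{FR,FO}. The sign in (5) will not matter. Note that (2) and (5) imply that $\cR$ converges on $V_j\otimes V_k^u$ for $\re u>30$.

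\subsection{Infinite Dimensional Representations}
The integrable highest weight modules $L(\Lambda)$ have their classical characters and tensor product multiplicities \cite[Chapter 33]{Lu}. They are real, and they are unitary by continuity from $q=1$. We use the same symbol for the Hilbert space completion, and $\widehat L(\Lambda)$ for the product of the weight spaces. We put $H=L(\Lambda_0)$, with highest weight vector $v_0$.

The degree operator $D$ acts on the weight $\Lambda-\beta$ by $(\rho,\beta)/30$. A finite vector is a finite sum of eigenvectors of $D$. For any operator $X$ we write
\[
X(u)=q^{uD}Xq^{-uD}.
\]
Unless the operators are bounded, identities are understood for matrix elements between finite vectors.

The modules of level two are $L_1=L(2\Lambda_0)$, $L_2=L(\Lambda_1)$ and $L_3=L(\Lambda_7)$. Hence
\begin{equation}\label{coset}
H\otimes H=\bigoplus_{a=1}^3L_a\otimes\Omega_a,
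\end{equation}
where $\Omega_a$ is a space of singular vectors. Let $\mathsf L$ act on a singular vector of weight $\nu$ by $-(\nu,\nu+2\rho)/64$. At $q=1$, the space $\Omega_a$ is the irreducible Virasoro module of central charge $1/2$ and lowest weight
\[
\mathsf h_1=0,\qquad \mathsf h_2=1/16,\qquad \mathsf h_3=1/2,
\]
and $\mathsf L$ is its grading \cite{KW}. So $\chi_a(x)=\tr_{\Omega_a}x^{\mathsf L}$ are the Ising characters for every $q$.

\begin{lem}\label{braid}
The operator $B=\check\cR_{H,H}^{-1}$ acts on $L_a\otimes\Omega_a$ as $1\otimes(-1)^{a-1}q^{32\mathsf L}$.
\end{lem}
\begin{proof}
The quantum Casimir element gives $B^2=q^{64\mathsf L}$. By continuity the signs are those of the flip at $q=1$. The flip commutes with the Virasoro algebra, so it is constant on each $\Omega_a$. It is $1$ on $v_0\otimes v_0$ and $-1$ on $f_0v_0\otimes v_0-v_0\otimes f_0v_0$. In homogeneous grade two, the symmetric square of $H$ contains $\mathbf{3875}$ twice, while $L_1\otimes\Omega_1$ contains it at most once. So the flip is $1$ on $\Omega_3$.
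\end{proof}

\section{Vertex Operators}
We now establish the analytic properties of the type I vertex operators of \cite{FR,DFJMN} for all $0<q<1$.

A vertex operator with values in a finite dimensional module $M$ is a homomorphism $\Phi:L(\Lambda)\to\widehat L(\Lambda')\otimes M$ defined on finite vectors. By \cite{DJO}, the leading coefficient identifies the space of these with
\begin{equation}\label{DJO}
\{m\in M:\ \mathrm{wt}\,m=\Lambda-\Lambda',\ \ e_i^{(\Lambda',\alpha_i)+1}m=0\ \text{ for all }i\}.
\end{equation}
If $\Phi$ has values in $M$, then $\Phi(u)$ has values in $M^u$.

Each generator of $U$ is an orthogonal direct sum of finite matrices, with norm $e^{O(\sqrt n)}$ in degree $n$. Hence bounded intertwiners of unitary modules are closed under adjoints and products. For the same reason, a product of vertex operators is a vertex operator whenever the sum over the intermediate degree converges geometrically.

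\subsection{Convergence and Uniqueness}
\begin{lem}\label{decay}
Let $M$ be a tensor product of modules $V_j$, and let $\Phi$ be a vertex operator of level $\ell\ge1$ with values in $M$. Then $\|q^{-sD}\Phi x\|<\infty$ for all finite $x$ and all $s<30+\ell$. Moreover $\Phi$ is a multiple of an isometry.
\end{lem}
\begin{proof}
Write the image of the highest weight vector as
\[
\xi^+=\sum_\beta q^{(\Lambda+2\rho,\beta)/2}\xi_\beta,\qquad \xi_\beta\in L(\Lambda')_{\Lambda'-\beta}\otimes M.
\]
Only those $\beta$ at bounded distance from $\Z\delta$ occur. The condition $\Delta(e_i)\xi^+=0$ reads
\begin{equation}\label{sing}
(e_i\otimes1)\xi_{\beta+\alpha_i}=-(1\otimes e_i)\xi_\beta.
\end{equation}
It follows that $\xi^-=\sum q^{-(\Lambda+2\rho,\beta)/2}\xi_\beta$ is singular for the opposite coproduct. We replace $M$ by its affinization and regard $\xi^\pm$ as vectors of weight $\Lambda$. A singular vector is determined by its component $\beta=0$, so $\cR\xi^+$ is a non-zero multiple of $\xi^-$. On $\xi_\beta$ the operator $\mathsf t$ is the scalar $(\Lambda,\beta)+O(1)$.

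We pair the $\beta$-component of this relation with $\xi_\beta$. For $y\in U^-_{-\gamma}$, \eqref{sing} gives $(y^*\otimes1)\xi_\beta=(1\otimes\bar y)\xi_{\beta-\gamma}$, where $\bar y$ is the action of $y$ on $\bar M$. Hence
\[
|\langle\xi_\beta,\Theta_\gamma\xi_{\beta-\gamma}\rangle|\le Cm_\gamma\|\xi_{\beta-\gamma}\|^2,
\]
where $m_\gamma$ is the norm of $\Theta_\gamma$ on $\bar M\otimes M$. Fix $\eta>0$ and put $y_\beta=q^{(\eta\rho-\Lambda,\beta)}\|\xi_\beta\|^2$. We obtain
\[
y_\beta\le C\sum_\gamma m_\gamma q^{(1+\eta)(\rho,\gamma)}\,q^{2(\Lambda+\rho,\beta-\gamma)}y_{\beta-\gamma}.
\]
The sum $\sum m_\gamma q^{(1+\eta)(\rho,\gamma)}$ is finite, because $\cR$ converges on $\bar M\otimes M^u$ for $\re u>30$. Summing over $(\rho,\beta)\le n$ therefore gives $\sum y_\beta\le C'\sum q^{2(\rho,\beta)}y_\beta$, with $C'$ independent of $n$. All but a fixed finite number of terms on the right are absorbed by half of the left side. So $\sum_\beta y_\beta<\infty$.

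The squared norm of the $\beta$-component of $\xi^+$ is $y_\beta q^{(2\Lambda+2\rho-\eta\rho,\beta)}$, and $(\Lambda+\rho,\delta)=30+\ell$. This proves the estimate for the highest weight vector. Applying generators gives it for all finite $x$. Finally $\langle\Phi x,\Phi y\rangle$ is a contravariant form on $L(\Lambda)$, so it is a multiple of $\langle x,y\rangle$.
\end{proof}

\begin{lem}\label{unique}
If $M$ is simple, a vertex operator $H\to\widehat H\otimes M$ is unique up to a scalar.
\end{lem}
\begin{proof}
Let $M^\vee$ be the dual for which $M\otimes M^\vee\to\C$ is a homomorphism. Contraction with $\Phi v_0$ is a map $\psi:\C_{\Lambda_0}\otimes M^\vee\to\widehat H$ of modules over the Borel subalgebra. Its source is simple \cite{Bo}, so $\psi$ is determined by the image of the highest weight vector of $M^\vee$.

This image is a joint eigenvector of Drinfeld's Heisenberg generators $a_{i,m}$ $(m>0)$, with eigenvalues depending only on $M$. Each classical weight space of $H$ is an irreducible Fock module \cite{FJ}. In a completed Fock module such an eigenvector is unique up to a scalar.
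\end{proof}

\subsection{Vertex Operators of Level One}
Let $H_{(r)}$ be the completion of the finite vectors in the norm $\|q^{-rD}x\|$. We use the same notation for other graded spaces.

\begin{prop}\label{VO}
For each $j$ there is a real unitary vertex operator $\Phi_j:H\to H\otimes V_j$. Let $S_j=\Phi_j^*$, and let $S_\alpha$ be its components in a real orthonormal weight basis of $V_j$.
\begin{itemize}
\item[(1)] $S_\alpha^*=\sum_\beta J_{\alpha\beta}S_\beta(30)$, with $J$ real, symmetric and orthogonal. The operators $S_\alpha(u)$ are uniformly bounded for $0\le\re u\le30$.
\item[(2)] For $|\re u|<32$ there is a meromorphic family of homomorphisms $R(u):V_j\otimes V_k^u\to V_k^u\otimes V_j$, unitary for $\re u=0$, such that
\[
S_k(u)(S_j\otimes1)=S_j(S_k(u)\otimes1)R(u).
\]
\item[(3)] $S_\alpha(u):H_{(r)}\to H_{(r')}$ is bounded if $r'<r$, $r'<\re u+1$ and $r>\re u-31$.
\item[(4)] Let $m:V_k^{-s}\otimes V_k^s\to M$ be one of the maps in Proposition \ref{facts}(3). Let $\Phi_M=S_M^*$ be the composite of the $\Phi_l$ for the factors of $M$. After rescaling $m$,
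\[
m(\Phi_k(-2s)\otimes1)\Phi_k=\Phi_M(-s),\qquad S_M(s)m=S_k(2s)(S_k\otimes1).
\]
\end{itemize}
\end{prop}
\begin{proof}
We first consider those $j$ for which a non-zero vertex operator exists. We normalize it to be an isometry by Lemma \ref{decay}. Its components are linearly independent, because $V_j$ is simple.

{\it Crossing.} The adjoint of the intertwining relation shows that the $S_\alpha$ are the components of a vertex operator with values in $V_j^*\cong V_j^{-30}$. Lemma \ref{unique} gives the formula in (1), with $J$ a real multiple of an orthogonal matrix. Taking adjoints gives $J^2=1$, so $J$ is orthogonal and symmetric. Thus $S_\alpha(u)$ is bounded on the lines $\re u=0,30$, and the three lines theorem bounds it between them.

{\it Exchange.} By (1) and Lemma \ref{decay}, the matrix elements of $(\Phi_j(u)\otimes1)\Phi_k(u')$ converge geometrically for $\re(u-u')<32$. They do not all vanish identically, since the product is an isometry for imaginary $u,u'$. For generic $u-u'$ the two tensor products are simple and isomorphic. Lemma \ref{unique} gives
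\begin{equation}\label{exch}
(\Phi_j(u)\otimes1)\Phi_k(u')=R'(u-u')\,(\Phi_k(u')\otimes1)\Phi_j(u),
\end{equation}
where $R'$ is a meromorphic family of homomorphisms on $|\re(u-u')|<32$. The adjoint of \eqref{exch} is the relation in (2).

{\it Unitarity.} Take $j=k$, write $V=V_j$, and let $(u,u')\to(0,-30)$. The leading Laurent coefficient of $R'$ lies in
\[
\mathrm{Hom}(V^*\otimes V,V\otimes V^*)\cong\mathrm{End}(V\otimes V)=\C.
\]
So it is a non-zero multiple of the evaluation followed by the coevaluation. The evaluation sends the product on the right of \eqref{exch} to $\sum S_\alpha S_\alpha^*=1$. The left side tends to $(S_\alpha^*S_\beta)$, which is finite and non-zero. Hence $R'$ is regular there, and $S_\alpha^*S_\beta$ is a constant times $\delta_{\alpha\beta}$. Since $\Phi_j\Phi_j^*$ is a non-zero projection, the constant is $1$. So $\Phi_j$ is unitary, and $R(u)$ is unitary for $\re u=0$.

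{\it Growth.} Take $j=k$ and $(u,u')=(s,-30-s)$ in \eqref{exch}, with $0<s<1$ generic. By (1), this expresses $\langle S_\alpha(-s)x,S_\beta(-s)x\rangle$ linearly through the inner products of the components of $\Phi_j(s)x$. Therefore
\[
\|S_\alpha(-s)x\|\le C\|\Phi_j(s)x\|\qquad(x\text{ finite}).
\]
Let $P_n$ be the projection on $D\le n$, and put $a_n=\|\Phi_j(s)P_n\|$. Taking adjoints, we get $\|P_n\Phi_j(s)\|\le C'a_n$. Since $\|\Phi_j\|=1$, we also have $\|(1-P_n)\Phi_j(s)P_{n+K}\|\le q^{-sK}$. Thus
\[
a_{n+K}\le C'a_n+q^{-sK}\qquad\text{for every }K,
\]
and so $a_n=e^{o(n)}$. By (1) and by adjoints, $q^{\eta D}S_\alpha(s')q^{\eta D}$ is bounded for all $\eta>0$ and generic $s'\in(-1,31)$. Choosing such an $s'$ between $\re u-r$ and $\re u-r'$ proves (3).

{\it Existence and fusion.} For $j=1,7$ the $U_q(E_8)$-invariant vector lies in \eqref{DJO}, because twice a root is not a weight of $V_j$. Suppose now that $\Phi_k$ exists, and let $m$ be as in (4). The vertex operator $m(\Phi_k(-2s)\otimes1)\Phi_k$ is non-zero, since $\Phi_k$ is onto and has independent components. Its conjugate by $q^{sD}$ has values in $M$, and is bounded by Lemma \ref{decay}.

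If $\Phi_l$ exists for all neighbours $l$ of $k$ but one, we place that one last in $M$ and remove the other factors with the unitaries $S_l$. This yields the missing operator. Taking $k=1,2,3,4,7,5$ in turn, we reach all nodes.

Lemma \ref{unique} now gives the first formula in (4). Multiplying by unitaries and conjugating by $q^{sD}$, we obtain successively
\[
m(\Phi_k(-s)\otimes1)=\Phi_MS_k(s),\qquad S_M(s)m(\Phi_k\otimes1)=S_k(2s).
\]
The second formula follows.
\end{proof}

\subsection{Transfer Operators}
Let $\HS(H)$ denote the Hilbert--Schmidt operators on $H$. Following \cite{DFJMN}, we define for $0\le\re v\le30$
\begin{equation}\label{T}
T_k(v)Y=S_k(v)(Y\otimes1)\Phi_k(v-30)=\sum_{\alpha,\beta}J_{\alpha\beta}S_\alpha(v)YS_\beta(v).
\end{equation}

\begin{thm}\label{spec}
The $T_k(v)$ are commuting contractions with $T_k(v)^*=T_k(30-\bar v)$. Their joint spectral measure is carried by the disjoint union of the sets $\Sigma_\bn$. The spectral subspace of $\Sigma_0$ is $\C q^{30D}$.
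\end{thm}
\begin{proof}
The formula for the adjoint follows from Proposition \ref{VO}(1). For imaginary $v$, the $S_\alpha(v)$ are isometries whose ranges are orthogonal and span $H$. Hence $T_k(v)$ is unitary, with inverse $T_k(v+30)$. The three lines theorem gives $\|T_k(v)\|\le1$ in the strip.

For imaginary $v$ and bounded $X$ we have
\begin{equation}\label{Gamma}
T_k(v)(Xq^{30D})=\Gamma_{k,v}(X)q^{30D},\qquad\Gamma_{k,v}(X)=S_k(v)(X\otimes1)S_k(v)^*.
\end{equation}
The $\Gamma_{k,v}$ commute by Proposition \ref{VO}(2), so all $T_k(v)$ commute by analyticity. Proposition \ref{VO}(4) gives $T_k(v+1)T_k(v-1)=\prod_lT_l(v)^{I_{kl}}$. Under $v\mapsto v+\omega$, the components of $S_k$ and $\Phi_k$ acquire opposite phases. Thus the $T_k$ satisfy \eqref{Tsys}.

Write $T_k(v)=\sum_mq^{mv}T_{k,m}$, and realize the commuting normal operators $T_{k,m}$ as multiplications in a direct integral. If $Y$ is a matrix unit for a homogeneous basis, then $T_k(v)Y$ is holomorphic for $-1<\re v<31$, by Lemma \ref{decay} and crossing. Hence
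\[
\sum_mq^{2ms}\|T_{k,m}Y\|^2<\infty\qquad(-1<s<31).
\]
The matrix units form a countable total set. So at almost every point the multipliers $t_k(v)$ are holomorphic in this larger strip and satisfy \eqref{Tsys}. By the second relation they continue meromorphically to $\C$, and they have neither zeros nor poles in $|\re v|<1$.

Let $\mathbf m(v)\in\Z^8$ be the vector of their orders at $v$. Then $\mathbf m(v+1)+\mathbf m(v-1)=I\mathbf m(v)$. If $\re v\notin\Z$, then $\mathbf m$ vanishes at two consecutive points of $v+\Z$, and hence on all of it. If $\zeta\in i\R$, then $\mathbf m(\zeta+l)=c(l)\mathbf m(\zeta+1)$, and $\mathbf m(\zeta+1)\ge0$.

So $t$ has the divisor of the tuple with $\mathbf m_j(\zeta+1)$ particles of species $j$ at rapidity $\zeta$. The ratios of the two tuples are constants $\varepsilon_k=\pm1$ with $\prod_l\varepsilon_l^{I_{kl}}=1$. They equal $1$, because $I$ is invertible modulo $2$. This proves the second assertion. Note that
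\begin{equation}\label{count}
-\operatorname{ord}_{v=31+\zeta}t_k=\#\{\text{particles of species $k$ with rapidity }\zeta\}.
\end{equation}

The subspace of $\Sigma_0$ contains $q^{30D}$. It is graded and stable under adjoints, so it suffices to consider a homogeneous element $Y$ which does not raise the degree. From $T_1(v)Y=Y$ we see that $X=Yq^{-30D}$ commutes with all homogeneous components of $\Phi_1$. Also $Xv_0\in\C v_0$.

The space generated from $v_0$ by these components contains $f_0v_0$, since otherwise \eqref{sing} would give a trivial submodule of $V_1$. By the intertwining relation this space is then stable under all $f_i$, so it contains every finite vector. Hence $X$ is a scalar.
\end{proof}

\section{Dynamical Tensor Product}
In \cite{Ko} the two moment maps of a module differ by its weight and by its level, $r=r^*+c$. The space $\Omega=\bigoplus_a\Omega_a$ has this structure with $c=1$. One label is the weight of the first factor in \eqref{coset}, with $r^*=1+30$. The other is the level two weight $a$, with $r=2+30$. We realize the corresponding tensor product directly, so that no presentation of the elliptic algebra is needed. For $\widehat{\mathfrak{sl}}_2$, multiplicity spaces were proposed as the states of face models in \cite{JMO}.

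\subsection{Face Type Vertex Operators}
\begin{dfn}
Let $\mathbb V^j_{ab}$ be the space of vertex operators $L_a\to L_b\otimes V_j$, with the inner product given by the scalar $\Phi^*\Phi'$. We set
\[
(\Omega\tot\mathbb V^j)_a=\bigoplus_b\Omega_b\otimes\mathbb V^j_{ab}.
\]
Regarding $\xi\in\Omega_b$ as an intertwiner $L_b\to H\otimes H$, we define the face type vertex operator $\Omega\tot\mathbb V^j\to\Omega$ by $\xi\otimes\Phi\mapsto(1\otimes S_j)(\xi\otimes1)\Phi$.
\end{dfn}
This map is unitary, because $1\otimes S_j$ is. Choose real orthonormal bases $\{\Phi_e\}$ of the spaces $\mathbb V^j_{ab}$. The components $S_e:\Omega_b\to\Omega_a$ are isometries whose ranges are orthogonal and span $\Omega$, and
\begin{equation}\label{split}
1\otimes\Phi_j=\sum_e\Phi_e\otimes S_e^*.
\end{equation}

On $L_a\otimes\Omega_a$ we split the total degree as $D\otimes1+1\otimes D$, fixing the additive constants by $\tr_{L_a}q^{60D}=1$. Then
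\begin{equation}\label{sa}
q^{60D}=\tilde s_aq^{60\mathsf L}\quad\text{on }\Omega_a
\end{equation}
for some $\tilde s_a>0$. Each $S_e$ is a finite combination of matrix elements of the $1\otimes S_\alpha$ between homogeneous vectors of $L_a$ and $L_b$. So it obeys the bounds in Proposition \ref{VO}(1) and (3).

Put $\cF=\bigoplus_a\HS(\Omega_a)$. It embeds isometrically in $\HS(H\otimes H)$ by $Y\mapsto\bigoplus_aq^{30D}\otimes Y_a$. By \eqref{split}, the operators $1\otimes T_k(v)$ preserve $\cF$ and act on it by
\begin{equation}\label{TF}
T_k(v)Y=\sum_eS_e(v)\,Y\,S_e^*(v-30).
\end{equation}
Theorem \ref{spec} gives a decomposition $\cF=\bigoplus_\bn\cF_\bn$. An element of $\cF_0$ has the form $Y'\otimes q^{30D}$ in $\HS(H\otimes H)$. The homogeneous components of $Y'q^{-30D}\otimes1$ commute with $\Delta(U)$, so they are scalars. Hence $\cF_0=\C q^{30D}$.

Now take $j=1$. We claim that $\dim\mathbb V^1_{ab}$ is $1$ if $a\sim b$, and $0$ otherwise. The weights of $V_1$ are the roots, each once, and zero, nine times. On the zero weight space $e_i^2=0$, and the nine maps $e_i$ have rank at most one and no common kernel. This settles $a=b$ in \eqref{DJO}. For $|a-b|=2$ the difference of the highest weights has square length $4$. For $|a-b|=1$ it is a root, and the conditions in \eqref{DJO} hold because they lead to weights of square length greater than $2$.

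We write $S_{ab}:\Omega_b\to\Omega_a$ for the corresponding isometries, with $S_{13}=S_{31}=0$. We put $A=q^{10D}$ on $\Omega$.

\begin{prop}\label{corner}
For a suitable choice of the signs of the $S_{ab}$ we have $S_{ab}^*=S_{ba}(30)$. Moreover there are symmetric constants $\tilde w_{abc}$, zero if both $1$ and $3$ occur and positive otherwise, such that for $u=10,20$
\begin{align}
S_{ab}(u)&=\sum_c\tilde w_{abc}\,S_{ac}(u-10)S_{cb}(u+10),\label{up}\\
S_{ab}(u+10)S_{bc}(u-10)&=\tilde w_{abc}\,S_{ac}(u).\label{down}
\end{align}
\end{prop}
\begin{proof}
Insert \eqref{split} in Proposition \ref{VO}(1). Uniqueness at level two gives $S_{ab}^*=\gamma_{ab}S_{ba}(30)$ with real $\gamma_{ab}$, and adjoints give $\gamma_{ab}\gamma_{ba}=1$. Since $T_1(0)$ is isometric on $\cF$, we have $\gamma_{ab}=\pm1$. We choose the signs of $S_{21}$ and $S_{32}$ so that $\gamma_{ab}=1$ for $a\ne b$.

In the same way, the first formula of Proposition \ref{VO}(4) with $s=10$ gives \eqref{up} for $u=20$, with real constants. Multiplying it on the right by $S_{bc}$ gives \eqref{down} for $u=10$, up to the factor $\gamma_{bc}$. The other values of $u$ follow by conjugation.

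In particular $S_{ba}^*AS_{ba}$ is a real multiple of $A^2S_{aa}A^{-1}$. For $a\sim b$ the former is positive and non-zero. So the latter is self-adjoint, which means $\gamma_{aa}=1$. We choose the sign of $S_{aa}$ to make it positive, and then $\tilde w_{aba}>0$.

The adjoint of \eqref{down} gives $\tilde w_{abc}=\tilde w_{cba}$. The adjoint of \eqref{up} gives $\tilde w_{abc}=\tilde w_{bac}$, because its non-zero operator products are linearly independent. Every allowed triangle has two equal heights, so all allowed weights are positive.
\end{proof}
These relations are a three-state form of the corner transfer matrix equations of Baxter and Tsang \cite{BT}. In Section 5 we show that $\tilde w$ is proportional to \eqref{weights}.

\subsection{The Eight Particles}
Fix $j$. From now on $S_j$ and $S_k$ act on the second factor of $H\otimes H$, and we omit identity factors. Put
\[
G=S_jBS_j^*.
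\]
This operator acts on $\Omega$ alone, as $\sum_eS_eBS_e^*$. The operator $B^{-1}G$ is an analogue of the coset construction of the deformed Virasoro current in \cite{JS}.

By generic simplicity there is a meromorphic scalar $g_k(u)$ such that
\[
R(u)=g_k(u)\,\check\cR_{V_k^u,V_j}^{-1},
\]
with $R(u)$ as in Proposition \ref{VO}(2). On the line $\re u=0$, both $R$ and $\bar R$ are regular and invertible. So Proposition \ref{facts}(5) gives, for $\zeta\in i\R$,
\begin{equation}\label{order}
|\operatorname{ord}_{u=\zeta}g_k|=\begin{cases}1&\text{if }k=j\text{ and }\zeta\in\omega\Z,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{key}
For $-1<\re u<0$, the components $S_e$ of $S_k$ satisfy
\begin{equation}\label{E}
G\,S_e(u)=g_k(u)\,BS_e(u)B^{-1}\,G.
\end{equation}
\end{lem}
\begin{proof}
Through their homogeneous components, $S_j$ and $S_k$ are homomorphisms of graded modules, with $V_j$ and $V_k$ replaced by their affinizations. By naturality of the braiding, the operator $\tilde S_k=BS_kB^{-1}$ on $H\otimes H\otimes V_k$ is
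\[
\tilde S_k=(S_k\otimes1)(1\otimes\check\cR_{V_k,H}^{-1}),
\]
where $S_k$ on the right acts on the first factor. A second use of naturality gives $\tilde S_kS_j=S_j\tilde S_k\check\cR^{-1}_{V_k,V_j}$. Summing over the components, we obtain
\[
BS_k(u)B^{-1}S_j=S_j\,BS_k(u)B^{-1}\,\check\cR^{-1}_{V_k^u,V_j}
\]
as series in $q^{-u/30}$. Here the matrix elements of $S_jBS_k(u)B^{-1}$ are Laurent polynomials.

We now use Proposition \ref{VO}(3) on the scale $(H\otimes H)_{(r)}$. The operator $S_j$ sends the index $1$ to $1-\eta$, for any $\eta>0$, and $B^{-1}$ lowers the index by $32$. For $\re u<-\eta$, the operator $S_k(u)$ is defined on the index $-31-\eta$. Hence the left side converges for $\re u<0$, and the identity holds there by analytic continuation. For $-1<\re u<0$ it extends by continuity to vectors of index $1$.

Multiply it on the right by $g_k(u)B$. Using $S_jB=GS_j$ and Proposition \ref{VO}(2), we get
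\[
g_k(u)BS_k(u)B^{-1}GS_j=GS_jS_k(u)R(u)=GS_k(u)S_j.
\]
Finally compose with $\Phi_j$, which sends finite vectors to vectors of index $1$, and use \eqref{split}.
\end{proof}

\begin{prop}\label{particles}
For each $j$ we have $\cF_{(j)}\neq0$ and $g_k(u)=\tau_{kj}(u+1)$.
\end{prop}
\begin{proof}
Consider on $\Omega$ the non-zero matrix $X=q^{31D}B^{-1}Gq^{-D}$. The operator $q^{32D}B^{-1}$ is a constant on each $\Omega_a$, and $q^{(\eta-1)D}S_eq^{2D}$ is bounded for $\eta>0$ by Proposition \ref{VO}(3). Hence
\begin{equation}\label{temp}
\|X\|_\eta:=\|q^{\eta D}Xq^{\eta D}\|_{\HS}<\infty\qquad\text{for every }\eta>0.
\end{equation}
It follows that the matrix elements of $T_k(v)X$, defined by \eqref{TF}, converge and are holomorphic for $-1<\re v<31$. For $30<\re v<31$, put $u=v-31$. Then \eqref{E} and $\sum_eS_e(u)S_e^*(u)=1$ give
\[
T_k(v)X=q^{31D}\sum_eS_e(u)B^{-1}GS_e^*(u)\,q^{-D}=\phi_k(v)X,\qquad\phi_k(v)=\frac1{g_k(v-31)}.
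\]
By continuation, this holds in the whole strip.

Next we use an argument of Shnol' type. For $0<\re v<30$ and small $\eta$, the operator $T_k(v)$ in the norm $\|\cdot\|_\eta$ is unitarily equivalent to
\[
Y\mapsto\sum_eS_e(v+\eta)YS_e^*(v-30-\eta)\quad\text{on }\cF.
\]
The latter is norm continuous in $\eta$. Let $P$ be a polynomial in finitely many of these $T_k(v)$. By \eqref{temp} we have $|P(\phi)|\le\|P(T)\|_\eta$, and letting $\eta\to0$ gives $|P(\phi)|\le\|P(T)\|$. So $\phi$ is a character of the $C^*$-algebra generated by the $T_k(v)$ on $\cF$.

Therefore $\phi$ is a pointwise limit, on the open strip, of elements of sets $\Sigma_\bn$ with $\cF_\bn\ne0$. Elements of $\Sigma_\bn$ tend to zero there as $\bn\to\infty$, while $\phi\ne0$. Since each $\Sigma_\bn$ is compact, $\phi\in\Sigma_\bn$ for some $\bn$ with $\cF_\bn\neq0$. Comparing \eqref{count} with \eqref{order}, we see that $\phi$ consists of one particle, of species $j$ and rapidity $0$. Thus $\bn=(j)$, and $g_k(u)=1/\tau_{kj}(u+31)=\tau_{kj}(u+1)$.
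\end{proof}

\section{Boltzmann Weights}
We now identify the model found in Proposition \ref{corner}. Lemma \ref{key} supplies the required ellipticity.

\begin{prop}\label{ident}
The $\tilde s_a$ are proportional to the $s_a$, and the $\tilde w_{abc}$ are proportional to the $w_{abc}$.
\end{prop}
\begin{proof}
Take $j=k=1$. For imaginary $u$, the maps $\Gamma_{1,u}$ and $\Gamma_{1,0}$ of \eqref{Gamma} commute on the algebra of bounded operators on $\Omega$ that preserve each $\Omega_a$. Hence $(S_{ad}S_{dc'}(u))^*S_{ab}(u)S_{bc}$ commutes with this algebra, and is a scalar $\delta_{cc'}W_{abcd}(u)$. For $a\sim b\sim c\sim d\sim a$ we obtain
\begin{equation}\label{W}
S_{ad}^*S_{ab}(u)S_{bc}=W_{abcd}(u)\,S_{dc}(u).
\end{equation}
A non-zero homogeneous matrix element of $S_{dc}(u)$ is an exponential in $u$. So Proposition \ref{VO}(3) shows that $W=W_{abcd}$ is holomorphic for $-1<\re u<32$. Proposition \ref{corner} gives
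\begin{equation}\label{values}
\begin{gathered}
W(0)=\delta_{bd},\qquad W(10)=\tilde w_{abd}\tilde w_{bcd},\qquad W(20)=\tilde w_{abc}\tilde w_{acd},\\
W(30)=\delta_{ac},\qquad W_{abcd}(u)=W_{badc}(30-u).
\end{gathered}
\end{equation}

Put $W^0(u)=(\tilde s_b\tilde s_d/\tilde s_a\tilde s_c)^{u/60}W(u)$. By \eqref{sa}, this amounts to using $\mathsf L$ instead of $D$ in \eqref{W}. Both sides of \eqref{E} are bounded operators, by Proposition \ref{VO}(3). We place \eqref{E} for $S_{ab}$ between $S_{ad}^*$ and $S_{bc}$, and use $S_{ad}^*G=BS_{ad}^*$ and $GS_{bc}=S_{bc}B$. With Lemma \ref{braid} and Proposition \ref{particles}, this gives the first of the relations
\begin{align}
W^0(u)&=(-1)^{a+b+c+d}\,\tau_{11}(u+1)\,W^0(u+32)\qquad(-1<\re u<0),\label{per1}\\
W^0(u+\omega)&=e^{2\pi i(\mathsf h_a+\mathsf h_c-\mathsf h_b-\mathsf h_d)}\,W^0(u).\label{per2}
\end{align}
The second follows from the spectrum of $\mathsf L$.

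By \eqref{tau}, the function $\tau_{11}$ has winding number $N_{11}=2$ on the circles $|z|=q^s$, $0<s<1$. So \eqref{per1} shows that $W_{1122}$, which is not identically zero, has exactly two zeros in a period rectangle. By \eqref{values} they are $0$ and $30$. Put $x=\pi u/32$, so that $u=10$ is $x=\lambda$, and $u\mapsto u-\omega$ is the quasi-period $x\mapsto x-i\log p$. Let $\varrho(u)$ be the constant multiple of
\[
W_{1122}(u)\big/\bigl(\vartheta_1(x)\vartheta_1(3\lambda-x)\bigr)
\]
with $\varrho(0)=1$. It has no zeros, and $\varrho(30-u)=\varrho(u)$. Every $W^0/\varrho$ then extends to an entire theta function of order two, with multipliers determined by \eqref{per1} and \eqref{per2}.

Let $a'=a\pm1$ and $y=(1\pm2a)\lambda$. From $\mathsf h_a=0,\frac1{16},\frac12$ one checks that
\[
y\equiv\pi(\mathsf h_a-\mathsf h_{a'})\pmod\pi.
\]
The multipliers and the values at $u=0,30$ now determine
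\begin{align}
W^0_{aaa'a}&=\varrho\,\frac{\vartheta_1(3\lambda-x)\vartheta_4(y-x)}{\vartheta_1(3\lambda)\vartheta_4(y)},\label{W1}\\
W^0_{aa'aa'}&=\varrho\,\frac{\vartheta_1(3\lambda-x)\vartheta_1(2y+x)+(\tilde s_{a'}/\tilde s_a)\,\vartheta_1(x)\vartheta_1(2y-3\lambda+x)}{\vartheta_1(3\lambda)\vartheta_1(2y)}.\label{W2}
\end{align}
Put $\kappa=\varrho(10)\vartheta_1(\lambda)/\vartheta_1(3\lambda)$. Evaluating \eqref{W1} at $u=20$ and $u=10$ gives
\[
\tilde w_{aaa'}^2=\kappa\Bigl(\frac{\tilde s_{a'}}{\tilde s_a}\Bigr)^{1/3}\frac{\theta_{2a\mp1}}{\theta_{2a\pm1}},\qquad
\tilde w_{aaa}\tilde w_{aaa'}=\kappa\Bigl(\frac{\tilde s_{a'}}{\tilde s_a}\Bigr)^{1/6}\frac{\vartheta_1(2\lambda)\theta_{2a}}{\vartheta_1(\lambda)\theta_{2a\pm1}}.
\]
Thus $\tilde w/\sqrt\kappa$ is given by \eqref{weights}, with $\tilde s$ in place of $s$.

Finally we evaluate \eqref{W2} at $u=10$, where $W_{aa'aa'}=\tilde w_{a'a'a}^2$. The result is
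\[
\frac{\tilde s_{a'}}{\tilde s_a}\vartheta_1(\lambda)\vartheta_1(2y-2\lambda)
=\vartheta_1(\lambda)\vartheta_1(2y)\frac{\vartheta_4(y+2\lambda)}{\vartheta_4(y)}-\vartheta_1(2\lambda)\vartheta_1(2y+\lambda).
\]
By the three-term relation of Weierstrass, the right side equals
\[
-\vartheta_1(\lambda)\vartheta_1(2y+2\lambda)\,\vartheta_4(y-\lambda)/\vartheta_4(y+\lambda).
\]
For $y=(2a+1)\lambda$ this says $\tilde s_{a+1}/\tilde s_a=s_{a+1}/s_a$.
\end{proof}
Note that this identifies the model \eqref{weights} with an $E_8^{(1)}$ face model of level two, in agreement with the observation in \cite{BNW}.

\section{The Gibbs Measure and Its Spectrum}
It remains to show that the traces of vertex operators define a probability measure, and that $\cF$ is its Hilbert space. Rescaling all triangle weights does not change the Gibbs measures, so we work with $\tilde w$. We rescale the inner product of $\cF$ so that $\|A^3\|=1$.

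\subsection{The Space of States}
For integers $l\le r$, let $\cF_{[l,r]}$ be the space of families of Hilbert--Schmidt operators $Y(n):\Omega_{n_r}\to\Omega_{n_l}$, indexed by the words $n=(n_l\sim\dots\sim n_r)$. The formulae
\begin{equation}\label{ext}
Y(a,n)=S_{n_la}^*Y(n),\qquad Y(n,a)=Y(n)S_{n_ra}
\end{equation}
are compatible unitaries onto $\cF_{[l-1,r]}$ and $\cF_{[l,r+1]}$. They identify all these spaces with $\cF=\cF_{[0,0]}$. We write $\Pi(n)=S_{n_ln_{l+1}}\cdots S_{n_{r-1}n_r}$.

Consider lattice paths with steps $\epsilon$, $1$, $\bar\epsilon$. To such a step from height $a$ to height $b$ we assign $S_{ab}(0)$, $S_{ab}(10)$, $S_{ab}(20)$, respectively. Let $\Pi(\gamma,\sigma)$ be the product of these along a path $\gamma$, from left to right. If $\gamma'$ lies above $\gamma$ and has the same ends, then
\begin{equation}\label{push}
\Pi(\gamma,\sigma)=\sum\Bigl(\prod\tilde w\Bigr)\Pi(\gamma',\sigma).
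\end{equation}
The product is over the triangles between the paths, and the sum is over the heights at those of their vertices which are not on $\gamma$. Indeed, a triangle with lowest centre between the paths either stands on a horizontal step of $\gamma$ or fills a pair of steps $\bar\epsilon,\epsilon$. We add it by \eqref{up} or \eqref{down} and continue by induction.

\begin{dfn}
Let $f$ be a local function of the closed upper half plane. Choose a path $\gamma$ in that half plane, from $l$ to $r$, such that the closed region between $\gamma$ and the axis contains the support of $f$. We define $Y_f\in\cF_{[l,r]}$ by
\[
Y_f(n)=\sum_\sigma f(\sigma)\Bigl(\prod\tilde w\Bigr)A^2\Pi(\gamma,\sigma)A,
\]
where $\sigma$ runs over the configurations of the region that equal $n$ on the axis.
\end{dfn}
Prolonging $\gamma$ along the axis reproduces \eqref{ext}. Together with \eqref{push}, this shows that $Y_f\in\cF$ does not depend on $\gamma$. In particular $Y_1=A^3$. Multiplying $f$ by the indicator of an event on the axis acts on $Y_f$ by an orthogonal projection.

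\begin{lem}\label{shift}
The translations of $f$ by $1$ and by $\epsilon$ act on $Y_f$ as $T_1(30)$ and $T_1(20)$.
\end{lem}
\begin{proof}
By Proposition \ref{corner}, $T_1(v)Y=\sum S_{ab}(v)Y_bS_{ba}(v)$. The identification of $\cF_{[1,1]}$ with $\cF_{[0,0]}$ is $Y\mapsto\sum S_{ba}^*Y_bS_{ab}^*=T_1(30)Y$. This proves the first claim.

For the second we may therefore assume $l=0$. For the translated function $f'$, use the translated path with a step $\epsilon$ before it and a step $\bar\epsilon$ after it. Let $\mathsf w(n,n')$ be the weight of the row of triangles between $n=(n_0,\dots,n_{r+1})$ and $n'=(n'_0,\dots,n_r')$. Then
\[
Y_{f'}(n)=\sum_{n'}\mathsf w(n,n')\,S_{n_0n_0'}(20)\,Y_f\,\Pi(n')\,S_{n_r'n_{r+1}}(10).
\]
For fixed $n_0'$, applying \eqref{down} and \eqref{up} alternately gives
\[
S_{n_0'n_0}(20)\Pi(n)=\sum_{n'_1,\dots,n'_r}\mathsf w(n,n')\Pi(n')S_{n'_rn_{r+1}}(10).
\]
Hence $Y_{f'}(n)=(T_1(20)Y_f)\Pi(n)$, as required.
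\end{proof}

\begin{lem}\label{dense}
The vectors $Y_f$ are dense in $\cF$.
\end{lem}
\begin{proof}
Let $n,n'$ be words on $[0,r]$ with the same ends. Let $Z$ be the set of sites in the first row that are adjacent to $[1,r-1]$. Let $\mathsf v(n,\sigma)$ be the product of the weights of the triangles meeting $Z$, with the word $n$ on the axis. Put
\[
f=1_{\{\sigma=n\text{ on }[0,r]\}}\,1_{\{\sigma=2\text{ on }Z\}}\,\frac{\sum_{\sigma'}\mathsf v(n',\sigma')}{\mathsf v(n,\sigma)},
\]
where $\sigma'$ runs over the modifications of $\sigma$ on $Z$, and $0/0=0$. The height $2$ is compatible with every height, so the denominator vanishes only if the numerator does. By construction $Y_f(n)=Y_1(n')$, and the other components of $Y_f$ vanish. That is, $Y_f=A^3\Pi(n')\Pi(n)^*$.

The operators $\Pi(n')\Pi(n)^*$, for all $r$, span a $*$-algebra containing the projections on the $\Omega_a$. It suffices to show that it is irreducible on each $\Omega_a$. An operator $X$ on $\Omega_a$ in its commutant has the form
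\[
X=\sum_{n:\,n_0=a}\Pi(n)X_r\Pi(n)^*,\qquad\|X_r\|\le\|X\|,
\]
for every $r$. For $Y\in\HS(\Omega_a)$, crossing then gives
\[
\tr\bigl(Xq^{15D}Yq^{15D}\bigr)=\tr\bigl(X_r\,q^{15D}(T_1(15)^rY)q^{15D}\bigr).
\]
If $Y\perp A^3$, the right side tends to zero as $r\to\infty$, because $\cF_0=\C A^3$ and $|t_1(15)|<1$ outside $\Sigma_0$. So $q^{15D}Xq^{15D}$ is a multiple of $A^3$ on $\Omega_a$, and $X$ is a scalar.
\end{proof}

\subsection{Positivity}
Functions on the axis act diagonally on $\cF_{[l,r]}$. Hence there is a unique linear functional $\mu$ on the local functions of the whole lattice such that
\begin{equation}\label{mu}
\mu(f^\flat g)=\langle Y_f,Y_g\rangle.
\end{equation}
It is real, and $\mu(1)=1$. Nothing so far shows that it is positive. We deduce this by repeated reflections, in the manner of \cite{FILS}.

\begin{prop}\label{gibbs}
The functional $\mu$ is an invariant, reflection positive Gibbs measure.
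\end{prop}
\begin{proof}
Put $K(n)=A^2\Pi(n)A^{-1}$. This operator is of trace class, and by crossing its adjoint is $K$ of the reversed word. Consider a regular hexagon centred at the origin. If $\gamma$ consists of its three upper sides, with words $n^1,n^2,n^3$, then $A^2\Pi(\gamma,\sigma)A=K(n^1)K(n^2)K(n^3)$. So for a configuration $\sigma$ of the hexagon,
\begin{equation}\label{hex}
\mu(1_\sigma)=\Bigl(\prod\tilde w\Bigr)\frac{\tr\bigl(K(n^1)\cdots K(n^6)\bigr)}{\tr A^6},
\end{equation}
where the sides are read clockwise. This is invariant under rotation by $\pi/3$. By \eqref{mu} and Lemma \ref{shift}, $\mu$ is also invariant under reflection in the axis and translation along it. So it is invariant under all lattice symmetries, and is reflection positive for every lattice line.

Let $f$ be the indicator of a configuration on a finite set, translated into the upper half plane. Then $Y_f$ is obtained from $Y_1$ by applying, row by row, projections and the contraction $T_1(20)$. Hence $|\mu(f)|\le1$. By \eqref{hex}, the numbers $\mu(1_\sigma)$ with given boundary heights all have the same sign. Summing over the boundary heights, we obtain for every local function $g$
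\begin{equation}\label{crude}
|\mu(g)|\le C^{d}\|g\|_\infty,
\end{equation}
where $d\ge1$ bounds the diameter of the support and $C$ is an absolute constant.

Let $g$ be real and supported on one side of a lattice line. Let $g'$ be the product of $g$ and its mirror image. The Schwarz inequality gives $|\mu(g)|^2\le\mu(g')$, and $\|g'\|_\infty\le\|g\|_\infty^2$.

We apply this three times, each time in the highest horizontal line meeting the current support. The support then fits in a rectangle of width $d$ and height $8d$. Its extent is at most $8d$ along $\epsilon$ and at most $5d$ across $\epsilon$. After three more such reflections, in lines parallel to $\epsilon$, its diameter is at most $41d$. Repeating the whole procedure $m$ times and using \eqref{crude}, we get
\[
|\mu(g)|\le C^{d(41/64)^m}\|g\|_\infty.
\]
So $\mu$ has norm $1=\mu(1)$, and is a probability measure. The Gibbs property follows from \eqref{hex}, since the trace there depends only on the boundary heights.
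\end{proof}

\subsection{The Spectrum}
Let $\mathcal A_j$ be the following sets.
\[
\begin{array}{c|l@{\qquad\quad}c|l}
j&\mathcal A_j&j&\mathcal A_j\\\hline
1&1,11&3&3,9,11,13\\
7&7,13&6&6,8,12,14\\
2&2,10,12&4&4,8,10,12,14\\
8&6,10,14&5&5,7,9,11,13,15
\end{array}
\]
The recursion for $c(l)$ gives $\sum_{l=1}^{29}c_{1j}(l)z^l=\sum_{l\in\mathcal A_j}(z^l+z^{30-l})$. It also shows that the numbers $M_j=\sum_{l\in\mathcal A_j}\sin(\pi l/30)$ form a positive eigenvector of $I$, with eigenvalue $2\cos(\pi/30)$.

\begin{thm}\label{main}
For every $0<p<1$, Conjecture \ref{conj} holds for the measure \eqref{hex}. Its height probabilities are
\[
\mu(\sigma_0=a)=\frac{s_a\chi_a(q^{60})}{\sum_bs_b\chi_b(q^{60})}.
\]
The masses $m_j=-\log\|\mathsf T|_{\cH_{(j)}}\|$ are positive, and
\[
m_j=4\sqrt3\,M_j\,p^{8/15}(1+o(1))\qquad(p\to0).
\]
In particular the ratios $m_j/m_1$, in increasing order, tend to Zamolodchikov's values
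\[
1,\ \ 1.618,\ \ 1.989,\ \ 2.405,\ \ 2.956,\ \ 3.218,\ \ 3.891,\ \ 4.783\qquad(\text{to three decimals}).
\]
\end{thm}
\begin{proof}
By Propositions \ref{ident} and \ref{gibbs}, $\mu$ is an invariant, reflection positive Gibbs measure for the weights \eqref{weights}. By \eqref{mu} and Lemmas \ref{shift} and \ref{dense}, the map $f\mapsto Y_f$ is a unitary from $\cH_\mu$ onto $\cF$ which takes $(\mathsf U,\mathsf T)$ to $(T_1(30),T_1(20))$. Let $\cH_\bn$ correspond to $\cF_\bn$. Then (i) follows from Theorem \ref{spec} and $\cF_0=\C A^3$.

Proposition \ref{particles} gives $\cH_{(j)}\ne0$. For $\zeta\in i\R$, the unitary $Y\mapsto Y(\zeta)$ conjugates $T_k(v)$ into $T_k(v+\zeta)$. So the spectral measure class on the circle $\Sigma_{(j)}$ is invariant under rotations, and is therefore the Lebesgue class. This proves (ii). The height probabilities are $\tr_{\Omega_a}A^6/\tr A^6$, and we use \eqref{sa}.

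It remains to estimate the masses. The function $-\log|\tau_{1j}(v)|$ is the sum of the Green functions of the strip $0<\re v<30$ with poles at the zeros of $\tau_{1j}$. The Green function with pole $l$, evaluated at $20+iy$, is
\[
\sum_{n\ge1}\frac2n\sin\frac{2\pi n}3\,\sin\frac{\pi nl}{30}\,e^{-\pi n|y|/30}.
\]
Hence $m_j=\min_y\sum_{n\in\Z}F_j(y+n|\omega|)$, where $F_j$ is positive and independent of $p$, and $F_j(y)\sim2\sqrt3M_je^{-\pi|y|/30}$ as $|y|\to\infty$. As $p\to0$ we have $|\omega|\to\infty$, and the minimum is asymptotic to $4\sqrt3M_je^{-\pi|\omega|/60}$. Finally $e^{-\pi|\omega|/60}=p^{8/15}$.
\end{proof}

The curves in Theorem \ref{main} agree with those predicted in \cite{MO,BS,HJKOS}, and the height probabilities agree with those of \cite{WPSN}. For small $p$, the part of the joint spectrum with $|\mathsf T|>e^{-2m_1}$ consists of the vacuum and arcs of exactly three curves. The other five particles lie above the two-particle threshold, and they are separated from the multi-particle states by the commuting operators $T_k(v)$.

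We have not determined the multiplicity of the spectrum, and we do not claim that the Gibbs measure is unique. The theorem concerns the dilute $A_3$ model. To pass to the nearest neighbour Ising model one would need a universality theorem, which we do not prove.

\end{document}
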